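\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[The KPZ exponents of the Kawasaki dynamics]{The KPZ exponents of the driven Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Kawasaki dynamics of a one-dimensional lattice of unbounded spins with a non-convex single-site potential, and add a drive of fixed strength. We show that, up to powers of $\log t$, the stationary current across a characteristic has variance $t^{2/3}$ if the macroscopic flux has non-zero curvature, and variance $t^{1/2}$ otherwise. This establishes the Kardar--Parisi--Zhang exponents without assuming solvability or monotonicity of the dynamics. The proof iterates the two-scale decomposition over all dyadic scales. This yields a change of variables that maps the Gibbs measure to that of the O'Connell--Yor polymer, and that matches the two drives up to an error controlled by the dissipation.
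\end{abstract}

\tableofcontents

\section{Introduction}

A conservative lattice system has two levels of macroscopic description: a deterministic hydrodynamic equation, and the random fluctuations around it. For the reversible Kawasaki dynamics of continuous spins, also called the Ginzburg--Landau model, both are classical in one dimension \cite{GPV,CY}. Dizdar, Menz, Otto and Wu \cite{DMOW} used the two-scale approach of \cite{GOVW} to obtain a rate in the hydrodynamic limit for non-convex potentials. They proposed a quantitative theory of the fluctuations as the next goal.

This article studies the fluctuations of the same system when a constant drive is added. Here even their order of magnitude has been unknown. The hydrodynamic equation becomes a hyperbolic conservation law, and to leading order the fluctuations travel along its characteristics. The prediction of \cite{BKS85,KPZ} is that, whenever the flux has non-zero curvature, the current across a characteristic fluctuates on the scale $t^{1/3}$, with correlation length $t^{2/3}$. These Kardar--Parisi--Zhang (KPZ) exponents should not depend on any other feature of the model.

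The known proofs do depend on other features. Exact formulas give the exponents for solvable models, see for example \cite{FS,IS}. Coupling arguments give them for the asymmetric simple exclusion process \cite{BS}, certain zero range processes \cite{BKS12}, the O'Connell--Yor polymer \cite{OY,SV} and the KPZ equation \cite{BQS}. These arguments need a monotone dynamics together with a microscopic form of convexity of the flux. The result closest to ours is due to Landon, Noack and Sosoe \cite{LNS}. They treat the totally asymmetric Ginzburg--Landau model for convex potentials that resemble the exponential, in particular with a third derivative of one sign. Quastel and Valk\'o \cite{QV07} reached all finite-range exclusion processes through a comparison theorem of Sethuraman \cite{Se}. All of those processes have the same invariant measures and, up to a factor, the same flux. For more general lattice gases, the resolvent method places the diffusivity, whose predicted order is $t^{1/3}$, only between $t^{1/4}$ and $t^{1/2}$, in the sense of Laplace transforms \cite{LQSY,QV13}. Finally, if the drive vanishes with the scaling parameter, the Ginzburg--Landau model converges to the KPZ equation \cite{DGP}. This does not determine the long-time behavior at a fixed drive.

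We prove the KPZ exponents, up to logarithmic factors, for every potential in the class of \cite{DMOW}, every non-zero drive, and every mean spin at which the flux has non-zero curvature. At the remaining values of the mean spin we prove the diffusive exponents. The class contains double-well potentials, for which the dynamics is not monotone. Except in the Gaussian case, the flux is neither convex nor concave.

The proof rests on the following observation. In terms of the height function, the dynamics is a Langevin equation with the constant mobility $\Id-\gamma J$, where $J$ is an antisymmetric discrete integration. The potential enters only through the Gibbs measure. We construct a change of variables that maps this measure to the Gibbs measure of the O'Connell--Yor polymer. On $N$ sites the matrix $J$ has norm of order $N$. Nevertheless, if three moments of the two measures agree, the change of variables alters $J$ only by a matrix of norm $(\log N)^C$, outside a negligible set. An error of this size can be absorbed by the dissipation, so the bounds of Sepp\"al\"ainen and Valk\'o \cite{SV} for the polymer carry over.

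Both tools have predecessors. Comparing two asymmetric dynamics whose difference is bounded by the Dirichlet form is the idea of \cite{Se,QV07}, and Quastel and Sarkar \cite{QS} applied it to semigroups. The change of variables is the dyadic quantile coupling of Koml\'os, Major and Tusn\'ady \cite{KMT}, and the gain from matching third moments is known in that theory \cite{Za}. A dyadic iteration of the two-scale decomposition was used for functional inequalities by Menz and Otto \cite{MO}. The new ingredient is an estimate on the \emph{derivative} of the coupling, together with the fact that this estimate makes dynamics with different Gibbs measures and different fluxes comparable.

We do not remove the logarithms, and we do not prove convergence to the Baik--Rains distribution. The result concerns the stationary process only.

\section*{Notations and conventions}

\begin{itemize}
\item The constants $0<c,C<\infty$ depend only on the potential, the drive and the mean spin. They may change from line to line.
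\item $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$.
\item $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ the associated operator norm, and $\|\cdot\|_q$ the $L^q$ norm of a random variable.
\item $\Phi$ is the standard Gaussian distribution function.
\item A hat marks an object that belongs to the reference dynamics.
\end{itemize}

\section{Setting and main result: The fluctuations of the driven Kawasaki dynamics}

As in \cite{DMOW}, the single-site potential has the form
\begin{equation}\label{e_psi}
\psi(x)=\tfrac12x^2+a_1x+\delta\psi(x),\qquad
\|\delta\psi\|_{L^\infty}+\|\delta\psi''\|_{L^\infty}<\infty,
\end{equation}
with $a_1\in\R$ and $\delta\psi\in C^2(\R)$. The macroscopic free energy is
\[
\varphi(m)=\sup_{\lambda\in\R}\Big\{\lambda m-\log\int e^{\lambda x-\psi(x)}dx\Big\}.
\]
Let $\nu_m$ be the probability measure with density proportional to $e^{\varphi'(m)x-\psi(x)}$. It has mean $m$, variance $1/\varphi''(m)$ and third central moment $-\varphi'''(m)/\varphi''(m)^3$.

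We write the spins as increments $x_i=h_i-h_{i-1}$ of a height function.

\begin{definition}[Driven Kawasaki dynamics]
Let $\gamma,m\in\R$ and let $(B_i)_{i\in\Z}$ be independent Brownian motions. The heights solve
\begin{equation}\label{e_dyn}
dh_i=\big((1-\gamma)\psi'(x_{i+1})-(1+\gamma)\psi'(x_i)\big)dt+\sqrt2\,dB_i,\qquad i\in\Z.
\end{equation}
Initially $h_0(0)=0$, and the spins $x_i(0)$ are independent with law $\nu_m$.
\end{definition}

The drift is Lipschitz, so Picard iteration gives a unique solution whose spins are bounded in $L^2$, uniformly in $i$ and locally uniformly in time. The spins form a stationary process (see Lemma~\ref{l_finite}). For $\gamma=0$ they follow the Kawasaki dynamics of \cite{DMOW}, on $\Z$ and in microscopic time. The variable $h_i(0)-h_i(t)$ is the total current from site $i$ to site $i+1$. Its mean is $2\gamma\varphi'(m)t$. Hence the macroscopic flux is $2\gamma\varphi'$, and the characteristic speed is
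\[
v=2\gamma\varphi''(m).
\]

\begin{theorem}[Fluctuation exponents of the driven Kawasaki dynamics]\label{t_main}
Assume \eqref{e_psi}. Let $\gamma\ne0$ and $m\in\R$, and set
\[
\beta=\begin{cases}1/3&\text{if }\varphi'''(m)\ne0,\\ 1/4&\text{if }\varphi'''(m)=0.\end{cases}
\]
There is a constant $C$ such that for all $t\ge C$ and all $k\in\Z$
\begin{equation}\label{e_main}
(\log t)^{-C}\le\frac{\Var h_k(t)}{t^{2\beta}+|k-vt|}\le(\log t)^C.
\end{equation}
Moreover, if $|k-vt|\le1$, then
\begin{equation}\label{e_main_prob}
\inf_{a\in\R}\PP\Big(|h_k(t)-a|\ge t^\beta(\log t)^{-C}\Big)\ge(\log t)^{-C}.
\end{equation}
\end{theorem}

\begin{remark}
For $\beta=1/3$, the estimate \eqref{e_main} contains both KPZ exponents. The height fluctuates on the scale $t^{1/3}$, and the fluctuations of the initial data take over at distance $t^{2/3}$ from the characteristic. By \eqref{e_main_prob}, the lower bound is not caused by polynomially rare events.

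The function $\varphi$ is real analytic, and it is quadratic only if $\psi$ is. So for every non-quadratic $\psi$ we have $\beta=1/3$ for all $m$ outside a discrete set.
\end{remark}

The theorem gives a quantitative fluctuation limit. When $\beta=1/3$, the fluctuation field on the length scale $\ell$ is transported rigidly up to times $\ell^{3/2}(\log\ell)^{-C}$.

\begin{corollary}
Let $\zeta\in C_c^1(\R)$, $\ell\ge1$, $t\ge C$ and $k=\lfloor vt\rfloor$. Then
\[
\Big\|\frac1{\sqrt\ell}\sum_{i\in\Z}\zeta\Big(\frac i\ell\Big)\big(x_{i+k}(t)-x_i(0)\big)\Big\|_2
\le\frac{t^\beta(\log t)^C}{\sqrt\ell}\int|\zeta'|.
\]
\end{corollary}

\begin{proof}
Sum by parts and apply the triangle inequality. By translation invariance, each $h_{i+k}(t)-h_i(0)$ has the law of $h_k(t)$, and the common mean drops out.
\end{proof}

\section{Proof of Theorem~\ref{t_main}: Comparison with a solvable dynamics}\label{s_main}

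The proof has two steps. The first is static: we construct a change of variables between our system and a solvable one (Theorem~\ref{t_map}). The second is dynamic: we show that such a change of variables makes the fluctuations of the two systems comparable (Theorem~\ref{t_comp}).

We begin with a normalization. Adding an affine function to $\psi$, or translating the spins, changes the heights by a deterministic amount. Dividing the heights by $\sqrt\chi$ and time by $\chi$ replaces $\psi$ by $\psi(\sqrt\chi\,\cdot)$. The map $h_i\mapsto-h_{-i}$ changes the sign of $\gamma$, and $h_i\mapsto-h_i$ replaces $\psi$ by $\psi(-\,\cdot)$. So the following is no restriction.

\begin{assumption}
We have $\gamma>0$, and $\nu_m=e^{-\psi}dx$ has mean $0$, variance $1$ and third moment $\kappa\ge0$. The potential has the form \eqref{e_psi}, with $\frac12x^2$ replaced by $\frac12a_2x^2$ for some $a_2>0$.
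\end{assumption}

Now $v=2\gamma$, the heights are centered, and $\beta=1/3$ exactly when $\kappa>0$.

\begin{definition}[Open chain]
For $h\in\R^{\{0,\dots,N\}}$ let $H(h)=\sum_{i=1}^N\psi(x_i)$. Define the matrices
\[
J_N=\big(\sgn(i-j)\big)_{0\le i,j\le N},\qquad M=\Id-\gamma J_N.
\]
The open chain is the solution of
\begin{equation}\label{e_open}
dh=-M\nabla H(h)\,dt+\sqrt2\,dB,
\end{equation}
started from independent spins with density $e^{-\psi}$.
\end{definition}

Let us agree that $\psi'(x_0)=\psi'(x_{N+1})=0$. Then $\partial_iH=\psi'(x_i)-\psi'(x_{i+1})$, and telescoping gives $(J_N\nabla H)_i=-\psi'(x_i)-\psi'(x_{i+1})$. So \eqref{e_open} coincides with \eqref{e_dyn} for $0<i<N$.

\begin{lemma}\label{l_finite}
The spins are stationary under \eqref{e_open} and under \eqref{e_dyn}. Let $t\ge C$, let $N\ge t^2$ be a power of two, and let $|k|\le N/4$. Then the two dynamics can be coupled so that the variable $h_k(t)$ of \eqref{e_dyn} and the variable $h_{N/2+k}(t)-h_{N/2}(0)$ of \eqref{e_open} differ by at most $1$ in $L^2$.
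\end{lemma}

The proof is given in Section~\ref{s_aux_dyn}. Next we choose a reference spin that has the same first three moments as a block of $b$ original spins.

If $\kappa=0$, let $b=1$ and let $e^{-\hat\psi}$ be the standard Gaussian density. If $\kappa>0$, consider a random variable $r$ with the log-gamma density $\Gamma(\theta)^{-1}\exp(-\theta r-e^{-r})$. In terms of the polygamma functions, its variance is $\Psi_1(\theta)$ and its skewness is $-\Psi_2(\theta)/\Psi_1(\theta)^{3/2}$. The skewness is positive and continuous in $\theta$, and it tends to $0$ as $\theta\to\infty$. We can therefore fix a power of two $b$ and a parameter $\theta>0$ for which it equals $\kappa/\sqrt b$. Let $e^{-\hat\psi}$ be the density of $\alpha(r-\E r)$, where $\alpha=(b/\Psi_1(\theta))^{1/2}$.

In both cases $\hat\psi$ is convex, and $e^{-\hat\psi}$ has mean $0$, variance $b$ and third moment $b\kappa$.

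\begin{definition}[Reference dynamics]
Let $N\ge2b$ be a power of two. The reference state is $(\hat h,z)\in\R^{N/b+1}\times\R^{N-N/b}$, with spins $\hat x_j=\hat h_j-\hat h_{j-1}$. Its Hamiltonian and mobility are
\[
\hat H=\sum_{j=1}^{N/b}\hat\psi(\hat x_j)+\tfrac12|z|^2,\qquad
\hat M=\gamma(\Id-J_{N/b})\oplus\Id.
\]
The reference dynamics has drift $-\hat M\nabla\hat H$. With $\hat\psi'(\hat x_0):=0$, it reads
\begin{equation}\label{e_ref}
d\hat h_j=-2\gamma\hat\psi'(\hat x_j)\,dt+\sqrt{2\gamma}\,d\hat B_j,\qquad
dz=-z\,dt+\sqrt2\,d\tilde B.
\end{equation}
Initially $(\hat x,z)$ has density proportional to $e^{-\hat H}$.
\end{definition}

The variable $z$ is independent of $\hat h$ and only serves to make the dimensions agree. For $\kappa>0$, the process $\hat h$ is the free energy of the stationary O'Connell--Yor polymer. The next statement is a consequence of \cite{SV}; see Section~\ref{s_aux_ref}.

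\begin{proposition}\label{p_ref}
Let $t\ge C$, $N\ge t^2$, and $k\in b\Z$ with $|k-vt|\le\frac23vt$. Then $\hat\Delta=\hat h_{(N/2+k)/b}(t)-\hat h_{N/(2b)}(0)$ satisfies
\begin{equation}\label{e_ref_var}
\E\hat\Delta^2\simeq t^{2\beta}+|k-vt|.
\end{equation}
There is a constant $\xi_0>0$ such that, if $|k-vt|\le b+1$, then
\begin{equation}\label{e_ref_cos}
\inf_{a\in\R}\E\big[1-\cos\big(\xi_0t^{-\beta}(\hat\Delta-a)\big)\big]\ge c.
\end{equation}
\end{proposition}

We can now state the static ingredient.

\begin{theorem}[Change of variables]\label{t_map}
For every sufficiently large power of two $N$ there is a $C^1$ diffeomorphism $\Theta:\R^{N+1}\to\R^{N/b+1}\times\R^{N-N/b}$, $h\mapsto(\hat h,z)$, of the form
\[
\hat h_j=h_{bj}+\Xi_j(x),\qquad \Xi_0=0,\qquad z=z(x),
\]
with the following properties. If the spins $x_i$ are independent with density $e^{-\psi}$, then $(\hat x,z)$ has density proportional to $e^{-\hat H}$. Moreover, the function
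\[
\cK=1+\max_j|\Xi_j|+\|D\Theta\|+\|(D\Theta)^{-1}\|+\|D\Theta\,M\,D\Theta^T-\hat M\|
\]
of the spins satisfies
\begin{equation}\label{e_K}
\E\big[\cK^8\,\mathbf 1_{\{\cK>K\}}\big]\le\frac1N,\qquad\text{where }K=(\log N)^C.
\end{equation}
\end{theorem}

The proof is given in Section~\ref{s_map}. The essential point is the last term of $\cK$, since $\|M\|$ itself is of order $N$.

To state the dynamic ingredient, we define for $\xi>0$ and a real random variable $Y$
\[
d_\xi(Y)^2=\xi^{-2}\,\E[1-\cos(\xi Y)]=\tfrac12\xi^{-2}\,\E|e^{i\xi Y}-1|^2.
\]
This functional is subadditive, $d_\xi(Y+Y')\le d_\xi(Y)+d_\xi(Y')$. It satisfies $d_\xi(Y)\le\|Y\|_2$, and $2d_\xi(Y)^2\to\E Y^2$ as $\xi\to0$.

\begin{theorem}[Comparison of the two dynamics]\label{t_comp}
Let $N$ and $K$ be as in Theorem~\ref{t_map}. Let $0\le t\le N$ and $j,l\in\{0,\dots,N/b\}$. For the open chain and the reference dynamics, set
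\[
\Delta=h_{bj}(t)-h_{bl}(0),\qquad\hat\Delta=\hat h_j(t)-\hat h_l(0).
\]
Then, uniformly in $\xi>0$ and $a\in\R$,
\begin{align*}
d_\xi(\Delta-a)^2&\lesssim K^{8}\big(d_\xi(\hat\Delta-a)^2+1\big),\\
d_\xi(\hat\Delta-a)^2&\lesssim K^{12}\big(d_\xi(\Delta-a)^2+1\big).
\end{align*}
\end{theorem}

The proof is given in Section~\ref{s_comp}. The main result follows quickly from these ingredients.

\begin{proof}[Proof of Theorem~\ref{t_main}]
Let $N$ be the power of two in $[t^2,2t^2)$, so that $K\le(\log t)^C$.

Suppose first that $|k-vt|\le vt/2$. Let $k'\in b\Z$ be closest to $k$, and apply Theorem~\ref{t_comp} with $bj=N/2+k'$ and $bl=N/2$. By Lemma~\ref{l_finite}, $\|h_k(t)-\Delta\|_2\le1+\sqrt b$. Taking $a=0$, letting $\xi\to0$ and using \eqref{e_ref_var}, we get
\[
cK^{-12}\big(t^{2\beta}+|k-vt|\big)-C\le\Var h_k(t)\le CK^8\big(t^{2\beta}+|k-vt|\big).
\]
For large $t$ this is \eqref{e_main}.

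Suppose now that $|k-vt|>vt/2$, and let $k_0=\lfloor vt\rfloor$. By stationarity, $\|h_k(t)-h_{k_0}(t)\|_2^2=|k-k_0|$. By the first case, $\|h_{k_0}(t)\|_2^2=o(t)$. Hence $\Var h_k(t)\simeq|k-vt|$, and \eqref{e_main} holds again.

Finally let $|k-vt|\le1$ and $\xi=\xi_0t^{-\beta}$. By \eqref{e_ref_cos} and Theorem~\ref{t_comp}, for large $t$ and all $a$,
\[
\E\big[1-\cos\big(\xi(h_k(t)-a)\big)\big]\ge\varepsilon:=cK^{-12}.
\]
Since $1-\cos w\le\varepsilon/2+2\cdot\mathbf 1_{\{|w|\ge\sqrt\varepsilon\}}$, the event $|h_k(t)-a|\ge\sqrt\varepsilon/\xi$ has probability at least $\varepsilon/4$. This is \eqref{e_main_prob}.
\end{proof}

\section{Proof of Theorem~\ref{t_comp}: Comparison of the two dynamics}\label{s_comp}

We solve the backward equations of both dynamics and estimate the difference of the solutions in $L^2$. The large antisymmetric part of the mobility drops out of this estimate. Only the difference of the two mobilities remains.

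Fix $\xi>0$. We identify two height functions if they differ by a constant in $(2\pi/\xi)\Z$. On the quotient, let $\mu$ be the probability measure under which $h_0$ is uniform and the spins are independent with density $e^{-\psi}$. Define $\hat\mu$ in the same way from $\hat H$. Both dynamics, and also $\Theta$, commute with vertical shifts. So they are defined on the quotients, and $\Theta$ maps $\mu$ to $\hat\mu$. The laws of $\Delta$ and $\hat\Delta$ do not depend on the initial value of $h_0$ or $\hat h_0$. Set
\[
F=\xi^{-1}\cos(\xi h_{bj}),\qquad G=\xi^{-1}\cos\big(\xi(h_{bl}+a)\big),
\]
and $f_s(h)=\E[F(h(s))\mid h(0)=h]$. Define $\hat F,\hat G,\hat f_s$ in the same way, with $\hat h_j$ and $\hat h_l$.

\begin{lemma}\label{l_semigroup}
The measure $\mu$ is invariant. The function $f_s$ is $C^2$ with $|\nabla f_s|\le e^{Cs}$, and $s\mapsto f_s$ is $C^1$ with values in $L^2(\mu)$. For every bounded $C^1$ function $u$ with $\nabla u\in L^2(\mu)$,
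\begin{equation}\label{e_weak}
\int u\,\partial_sf_s\,d\mu=-\int\nabla u\cdot M^T\nabla f_s\,d\mu.
\end{equation}
The same statements hold for $\hat\mu,\hat f_s,\hat M$, and in addition $|\nabla\hat f_s|\le1$.
\end{lemma}

The proof is given in Section~\ref{s_aux_dyn}.

\begin{proof}[Proof of Theorem~\ref{t_comp}]
Introduce the dissipations
\[
W=\int_0^t\!\!\int|\nabla f_s|^2\,d\mu\,ds,\qquad
\hat W=\int_0^t\!\!\int|\nabla\hat f_s|^2\,d\hat\mu\,ds.
\]
Averaging over the uniform vertical shift gives
\[
d_\xi(\Delta-a)^2=\E\big(F(h(t))-G(h(0))\big)^2.
\]
By the Markov property, this equals $\|F\|_2^2-\|f_t\|_2^2+\|f_t-G\|_2^2$. We apply \eqref{e_weak} with $u=f_s$, and argue in the same way for $\hat f_s$, which does not depend on $z$. The result is
\begin{equation}\label{e_split}
\begin{aligned}
d_\xi(\Delta-a)^2&=2W+\|f_t-G\|_2^2,\\
d_\xi(\hat\Delta-a)^2&=2\gamma\hat W+\|\hat f_t-\hat G\|_2^2.
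\end{aligned}
\end{equation}

Now pull the reference dynamics back by $\Theta$. Let
\[
g_s=\hat f_s\circ\Theta,\qquad u_s=f_s-g_s,\qquad
\tilde M=(D\Theta)^{-1}\hat M(D\Theta)^{-T},
\]
and let $\omega_s=|\nabla\hat f_s|\circ\Theta\le1$. The definition of $\cK$ gives
\begin{equation}\label{e_matrix}
\|\tilde M-M\|\le\cK^3,\qquad w\cdot\tilde Mw\ge c\cK^{-2}|w|^2,\qquad
\cK^{-1}\omega_s\le|\nabla g_s|\le\cK\omega_s.
\end{equation}
The function $u_s$ is bounded. Since $\cK\in L^8$, its gradient is square integrable in both coordinate systems. So we may use it in \eqref{e_weak} for both dynamics, and we obtain
\[
\frac d{ds}\frac12\|u_s\|_2^2=\int Q\,d\mu,\qquad
Q=-\nabla u\cdot M^T\nabla f+\nabla u\cdot\tilde M^T\nabla g.
\]
The symmetric part of $M$ is the identity. Hence $Q$ can be written in two ways:
\begin{align*}
Q&=-|\nabla u|^2+\nabla u\cdot(\tilde M-M)^T\nabla g\\
&=-\nabla u\cdot\tilde M\nabla u+\nabla u\cdot(\tilde M-M)^T\nabla f.
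\end{align*}
We apply \eqref{e_matrix} and Young's inequality to each line. In the first we also use $|\nabla f|\le|\nabla u|+\cK\omega$, and in the second $\omega\le\cK(|\nabla u|+|\nabla f|)$. This gives the pointwise bounds
\begin{align}
Q&\le-\tfrac14|\nabla f|^2+\cK^8\omega^2,\label{e_Q1}\\
Q&\le-c\cK^{-4}\omega^2+C\cK^8|\nabla f|^2.\label{e_Q2}
\end{align}

Since $\xi^{-1}\cos(\xi\,\cdot)$ is $1$-Lipschitz, both $|u_0|$ and $|G-\hat G\circ\Theta|$ are at most $\cK$. By \eqref{e_K}, their $L^2$ norms are $\lesssim K$.

Integrate \eqref{e_Q1} over space and time. Because $\omega\le1$ and $t\le N$, the contribution of $\cK^8\omega^2$ on $\{\cK>K\}$ is at most $1$, by \eqref{e_K}. Thus
\begin{equation}\label{e_en1}
\|u_t\|_2^2+W\lesssim K^2+K^8\hat W.
\end{equation}
For the converse, use \eqref{e_Q2} on $\{\cK\le K\}$. On the complement, \eqref{e_Q1} gives $Q\le-K^{-4}\omega^2+2\cK^8$. Integrating, we find
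\begin{equation}\label{e_en2}
\|u_t\|_2^2+K^{-4}\hat W\lesssim K^2+K^8W.
\end{equation}
Finally, $\|f_t-G\|_2$ and $\|\hat f_t-\hat G\|_2$ differ by at most $\|u_t\|_2+CK$. Inserting \eqref{e_en1} and \eqref{e_en2} into \eqref{e_split} gives the two claims.
\end{proof}

\section{Proof of Theorem~\ref{t_map}: The change of variables}\label{s_map}

We first explain informally why three moments are needed. We couple the Haar coefficients of the two spin configurations, from the largest scale to the smallest. Passing from spins to heights multiplies a coefficient on the scale $n$ by a factor $n$ in the Euclidean norm. So the coupled coefficients, and their derivatives, must agree up to $1/n$. The central limit theorem gives only $n^{-1/2}$. The term of that order is determined by the third moment, and therefore it cancels.

Let $p$ be either $e^{-\psi}$ or the density of $\hat x_1/\sqrt b$. It has mean $0$ and variance $1$. Its third moment $\kappa_p$ equals $\kappa$ in the first case and $\kappa/\sqrt b$ in the second. Let $q_n$ be the density of $n^{-1/2}(x_1+\dots+x_n)$ for independent $x_i$ with density $p$. In this section $n$ and $N$ are powers of two.

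\begin{definition}[Gaussian coordinates]
Let $x\in\R^N$ and let $I\subset\{1,\dots,N\}$ be a dyadic interval of length $n$. Set $\sigma_I=n^{-1/2}\sum_{i\in I}x_i$, and write $\sigma_*$ when $n=N$. If $n\ge2$, let $I_+$ and $I_-$ be the left and right halves of $I$, and define the Haar coefficient $\eta_I$ by
\begin{equation}\label{e_haar}
\sigma_{I_\pm}=(\sigma_I\pm\eta_I)/\sqrt2.
\end{equation}
Under $p^{\otimes N}$, the conditional density of $\eta_I$ given $\sigma_I=\sigma$ is
\[
\rho_n(\eta|\sigma)=\frac{q_{n/2}(y_+)\,q_{n/2}(y_-)}{q_n(\sigma)},\qquad y_\pm=\frac{\sigma\pm\eta}{\sqrt2}.
\]
Define
\[
Z_n(\sigma,\eta)=\Phi^{-1}\Big(\int_{-\infty}^\eta\rho_n(\cdot|\sigma)\Big),\qquad
Z_n^*(\sigma)=\Phi^{-1}\Big(\int_{-\infty}^\sigma q_n\Big).
\]
The map $\cZ_p:\R^N\to\R^N$ has the coordinates $Z_*=Z_N^*(\sigma_*)$ and $Z_I=Z_{|I|}(\sigma_I,\eta_I)$ for $|I|\ge2$.
\end{definition}

The densities $q_n$ are positive and $C^1$ with bounded derivative. Hence $Z_n$ is $C^1$, and it is a bijection in $\eta$ with $\partial_\eta Z_n>0$. In Haar coordinates $\cZ_p$ is triangular, so it is a $C^1$ diffeomorphism. Given all $\sigma_I$ with $|I|=n$, the corresponding $\eta_I$ are independent with densities $\rho_n(\cdot|\sigma_I)$. Therefore $\cZ_p$ maps $p^{\otimes N}$ to the standard Gaussian measure.

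We need two facts about a single step of this construction. Both are proved in Section~\ref{s_aux_quantile}. The first holds on all scales.

\begin{lemma}[Global bounds]\label{l_global}
Uniformly in $n\ge2$ and $(\sigma,\eta)\in\R^2$,
\begin{equation}\label{e_slope}
|\partial_\sigma Z_n|\lesssim\partial_\eta Z_n.
\end{equation}
If $(\sigma,\eta)$ has density $q_n(\sigma)\rho_n(\eta|\sigma)$, then each of the variables
\begin{equation}\label{e_list}
\sigma,\quad\eta,\quad Z_n,\quad Z_n^*,\quad(\partial_\eta Z_n)^{\pm1},\quad(\partial_\sigma Z_n^*)^{\pm1}
\end{equation}
has $L^q$ norm at most $Cq^2$, for all $q\ge2$.
\end{lemma}

The second is a Cornish--Fisher expansion with one derivative.

\begin{lemma}[Expansion on large scales]\label{l_expansion}
Let $\Lambda\ge C$ and $\Lambda^{10}\le n\le e^\Lambda$. On $\{|\sigma|,|\eta|\le\Lambda\}$ we have
\begin{align*}
Z_n(\sigma,\eta)&=\eta-\frac{\kappa_p}{2\sqrt n}\,\sigma\eta+O\Big(\frac{\Lambda^5}n\Big),\\
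Z_n^*(\sigma)&=\sigma-\frac{\kappa_p}{6\sqrt n}(\sigma^2-1)+O\Big(\frac{\Lambda^5}n\Big).
\end{align*}
The first derivatives of the remainders obey the same bound.
\end{lemma}

Let $\cR_p(x)\ge1$ be the largest absolute value of the variables \eqref{e_list}, evaluated at $(\sigma_I,\eta_I)$ with $n=|I|$, over all dyadic $I$ with $|I|\ge2$.

\begin{lemma}\label{l_bilip}
We have $\|D\cZ_p\|+\|(D\cZ_p)^{-1}\|\le N^C\cR_p$ everywhere. If $\Lambda\ge\max(C,\log N)$, then the left hand side is at most $\Lambda^C$ on $\{\cR_p\le\Lambda\}$.
\end{lemma}

\begin{proof}
A dot denotes the derivative in a direction $\dot x\in\R^N$. Let $s_n^2=\sum_{|I|=n}\dot\sigma_I^2$. By \eqref{e_haar},
\[
s_{n/2}^2=s_n^2+\sum_{|I|=n}\dot\eta_I^2\le s_1^2=|\dot x|^2.
\]
By \eqref{e_slope}, $|\dot Z_I|\lesssim\cR_p(|\dot\sigma_I|+|\dot\eta_I|)$. Summing over the scales gives $\|D\cZ_p\|\lesssim\cR_p\log N$.

For the inverse, let $\varepsilon_n$ be the maximum of $|\partial_\sigma Z_n|/\partial_\eta Z_n$ over the intervals of length $n$. Then $|\dot\eta_I|\le\cR_p|\dot Z_I|+\varepsilon_n|\dot\sigma_I|$. Consequently
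\[
s_N\le\cR_p|\dot Z|,\qquad s_{n/2}\le(1+\varepsilon_n)s_n+\cR_p|\dot Z|,
\]
and so $|\dot x|\lesssim\cR_p|\dot Z|\log N\prod_n(1+\varepsilon_n)$.

By \eqref{e_slope}, $\varepsilon_n\le C$, so the product is at most $N^C$. On $\{\cR_p\le\Lambda\}$, Lemma~\ref{l_expansion} gives $\varepsilon_n\lesssim\Lambda/\sqrt n$ for $n\ge\Lambda^{10}$. These scales contribute a bounded factor. There are at most $10\log_2\Lambda$ other scales, and they contribute at most $\Lambda^C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_map}]
\emph{Construction.} Let $\cZ$ be the Gaussian coordinates for $e^{-\psi}$ on $N$ sites. Let $\hat\cZ$ be those for the law of $\hat x_1/\sqrt b$ on $N/b$ sites. We identify the $j$-th reference site with the block $\{b(j-1)+1,\dots,bj\}$. Then $\hat\cZ$ is indexed by $*$ and by the dyadic intervals of length at least $2b$. Given $x$, put $Z=\cZ(x)$ and
\[
\hat x=\sqrt b\,\hat\cZ^{-1}\big(Z_*,(Z_I)_{|I|\ge2b}\big),\qquad
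z=(Z_I)_{2\le|I|\le b},\qquad\hat h_0=h_0.
\]
This defines a $C^1$ diffeomorphism $\Theta$ of the required form, and $(\hat x,z)$ has the required law.

Let $\Lambda=(\log N)^5$, and let $\cR$ be the larger of the quantities $\cR_p$ of $x$ and of $\hat x/\sqrt b$. It is a maximum of $O(N)$ variables. Lemma~\ref{l_global} and Markov's inequality with $q=(\log N)^2$ show that, for large $N$,
\begin{equation}\label{e_good}
\PP(\cR>\Lambda)\le e^{-(\log N)^2}.
\end{equation}
Also $\|\cR\|_q\lesssim q^2N$ for all $q\ge2$. Until the last step we work at a point where $\cR\le\Lambda$. We write $L$ for any quantity bounded by $\Lambda^C$. By Lemma~\ref{l_bilip},
\begin{equation}\label{e_bilip}
|\dot{\hat x}|+|\dot z|\le L|\dot x|,\qquad|\dot x|\le L(|\dot{\hat x}|+|\dot z|).
\end{equation}

\emph{Estimation of the Haar coefficients.} Let $\hat\sigma_I$ and $\hat\eta_I$ be the coefficients of $\hat x/\sqrt b$. For a family $w=(w_I)_{|I|=n}$ of functions of $x$, define at the given point
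\[
[w]_n=\max_I|w_I|+\sup_{|\dot x|\le1}\Big(\sum_I\dot w_I^2\Big)^{1/2}.
\]
The product rule gives $[w\tilde w]_n\le[w]_n[\tilde w]_n$. By \eqref{e_bilip}, each of $[\sigma]_n$, $[\eta]_n$, $[\hat\sigma]_n$, $[\hat\eta]_n$ is at most $L$ for $n\ge2b$.

An interval of length $n$ contains $n/b$ reference sites, and
\[
\frac{\kappa/\sqrt b}{\sqrt{n/b}}=\frac\kappa{\sqrt n}.
\]
So the expansions of Lemma~\ref{l_expansion} have the same coefficient in both systems. For $|I|=n\ge2b$ they read
\[
\eta_I-\frac\kappa{2\sqrt n}\sigma_I\eta_I+e_I=Z_I=\hat\eta_I-\frac\kappa{2\sqrt n}\hat\sigma_I\hat\eta_I+\hat e_I,
\qquad[e]_n+[\hat e]_n\le\frac Ln.
\]
For $n<b\Lambda^{10}$, the bound on $e$ and $\hat e$ follows directly from $\cR\le\Lambda$ and \eqref{e_slope}. We subtract the two expansions, and do the same for $Z_*$. This gives
\begin{equation}\label{e_boot}
\begin{aligned}
{}[\hat\eta-\eta]_n&\le\frac L{\sqrt n}\big([\hat\sigma-\sigma]_n+[\hat\eta-\eta]_n\big)+\frac Ln,\\
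[\hat\sigma-\sigma]_N&\le\frac L{\sqrt N}[\hat\sigma-\sigma]_N+\frac LN.
\end{aligned}
\end{equation}
In addition, \eqref{e_haar} implies
\begin{equation}\label{e_sum}
[\hat\sigma-\sigma]_n\le[\hat\sigma-\sigma]_N+\sum_{n<n'\le N}[\hat\eta-\eta]_{n'},
\end{equation}
where the sum runs over powers of two.

We use \eqref{e_boot} twice. Inserting the bound $L$ on the right gives $[\hat\eta-\eta]_n\le L/\sqrt n$ and $[\hat\sigma-\sigma]_N\le L/\sqrt N$. By \eqref{e_sum}, $[\hat\sigma-\sigma]_n\le L/\sqrt n$ for all $n\ge2b$. Inserting these improved bounds gives
\begin{equation}\label{e_key}
[\hat\eta-\eta]_n\le\frac Ln,\qquad[\hat\sigma-\sigma]_N\le\frac LN.
\end{equation}

\emph{Estimation of $\Xi$.} Consider the tent functions
\[
\tau_I(k)=|I|^{-1/2}\sum_{i\le k}\big(\mathbf 1_{I_+}(i)-\mathbf 1_{I_-}(i)\big).
\]
The function $\tau_I$ is supported in $I$ and bounded by $|I|^{1/2}$, so its Euclidean norm is at most $|I|$. If $|I|\le b$, it vanishes on $b\Z$. The Haar expansion therefore gives
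\[
\Xi_j=(\hat\sigma_*-\sigma_*)\frac{bj}{\sqrt N}+\sum_{|I|\ge2b}(\hat\eta_I-\eta_I)\,\tau_I(bj).
\]
Tents on the same scale have disjoint supports. By \eqref{e_key}, the scale $n$ contributes at most $L/\sqrt n$ to $\max_j|\Xi_j|$ and at most $L$ to $\|D_x\Xi\|$. The first term obeys the same bounds with $n=N$. There are at most $\log_2N$ scales, so
\begin{equation}\label{e_Xi}
\max_j|\Xi_j|+\|D_x\Xi\|\le L.
\end{equation}

\emph{Estimation of the mobility.} Define the linear maps $Ph=((h_{bj})_j,0)$ and $Sh=x$, and let $A=D_x(\Xi,z)$. Then
\[
D\Theta=P+AS,\qquad\|S\|\le2,\qquad\|A\|\le L,
\]
by \eqref{e_bilip} and \eqref{e_Xi}. In particular $\|D\Theta\|\le L$. For the inverse, \eqref{e_bilip} gives $|\dot x|\le L|D\Theta\,\dot h|$. Then $|P\dot h|\le|D\Theta\,\dot h|+L|\dot x|$, and $|\dot h|\lesssim|P\dot h|+|\dot x|$. Hence $\|(D\Theta)^{-1}\|\le L$.

The kernel $\sgn(i-j)$ has the two properties
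\[
PJ_NP^T=J_{N/b}\oplus0,\qquad(SJ_Nw)_i=w_i+w_{i-1}.
\]
The second shows that $\|SJ_N\|\le2$. Since $J_N$ is antisymmetric,
\[
D\Theta\,J_N\,D\Theta^T-J_{N/b}\oplus0=A\,(SJ_N)\,D\Theta^T-P\,(SJ_N)^TA^T,
\]
and the right hand side has norm at most $L$. The symmetric parts of $D\Theta\,M\,D\Theta^T$ and $\hat M$ are $D\Theta\,D\Theta^T$ and $\gamma\Id\oplus\Id$, which also have norm at most $L$. We conclude that $\cK\le(\log N)^C=:K$ on $\{\cR\le\Lambda\}$.

\emph{The exceptional set.} By Lemma~\ref{l_bilip}, the bounds \eqref{e_bilip} hold everywhere with $(N\cR)^C$ in place of $L$. So does \eqref{e_Xi}, because $\Xi_j$ is a difference of partial sums of $\hat x$ and $x$. The previous step then gives $\cK\le(N\cR)^C$ everywhere. The Cauchy--Schwarz inequality and \eqref{e_good} yield \eqref{e_K}.
\end{proof}

\section{Auxiliary results}

\subsection{Proof of the auxiliary results on the dynamics}\label{s_aux_dyn}

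\begin{proof}[Proof of Lemma~\ref{l_semigroup}]
The generator of \eqref{e_open} is
\[
\mathcal Lf=e^H\,\nabla\cdot\big(e^{-H}M^T\nabla f\big),
\]
because the antisymmetric part of $M$ contributes no second derivatives. The generator of \eqref{e_ref} has the same form with $\hat H$ and $\hat M$.

Neither process explodes. The drift of \eqref{e_open} is Lipschitz. The system \eqref{e_ref} can be solved successively in $j$, and the drift of $\hat h_j$ is non-increasing in $\hat h_j$. Since $\int\mathcal Lf\,d\mu=0$ for smooth compactly supported $f$, the measure $\mu$ is invariant, and so is $\hat\mu$.

Gronwall's lemma gives $|\nabla f_s|\le e^{Cs}$. Since $\hat\psi$ is convex, the flow of $\hat h$ preserves order. It also commutes with vertical shifts, so it is $1$-Lipschitz in the maximum norm. Hence $\nabla\hat f_s$ has $\ell^1$ norm at most $1$.

Both generators are elliptic with locally Lipschitz coefficients. By interior parabolic regularity, $f$ and $\hat f$ solve the backward equations classically. Moreover $\mathcal LF\in L^2(\mu)$, and $\partial_sf_s$ is the semigroup applied to $\mathcal LF$. So $\partial_sf_s$ is continuous in $L^2(\mu)$. The identity \eqref{e_weak} follows by integrating by parts against a cutoff and removing the cutoff by dominated convergence. The same argument applies to $\hat f$.
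\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_finite}]
We have just seen that the spins of the open chain are stationary. Relabel its sites as $-N/2,\dots,N/2$, and run it with the same initial heights and Brownian motions as \eqref{e_dyn}. Let $\epsilon_r(s)$ be the largest $L^2$ distance between the two heights at time $s$, over the sites $|i|\le N/2-r$.

By Gronwall's lemma, all drifts have $L^2$ norm at most $Ce^{Cs}$. So $\epsilon_0(s)\le Ce^{Cs}$. The two equations agree at interior sites, so $\epsilon_r(s)\le C\int_0^s\epsilon_{r-1}$ for $r\ge1$. Hence
\[
\epsilon_r(t)\le Ce^{Ct}\frac{(Ct)^r}{r!}.
\]
For $r=N/4\ge t^2/4$ and large $t$, this is at most $1$. Letting $N\to\infty$ at fixed $t$ shows that the spins of \eqref{e_dyn} are stationary.
\end{proof}

\subsection{Fluctuations of the reference dynamics}\label{s_aux_ref}

We recall the facts about the polymer that we use. Given independent standard Brownian motions $B_n$, let $\mathcal F_0(s)=\theta s+B_0(s)$ and
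\[
d\mathcal F_n=e^{-(\mathcal F_n-\mathcal F_{n-1})}ds+dB_n,\qquad n\ge1.
\]
The initial increments are independent with density $\Gamma(\theta)^{-1}\exp(-\theta r-e^{-r})$. Then $\mathcal F_n(s)$ is the stationary free energy, denoted $\log Z_n^\theta(s)$ in \cite{SV}. The following is known.
\begin{itemize}
\item[(P1)] For each $n$, the process $\mathcal F_n(\cdot)-\mathcal F_n(0)$ is a Brownian motion with drift $\theta$. This is the Burke property, see \cite{OY} and \cite[Section~3]{SV}.
\item[(P2)] For each $A<\infty$, we have $\Var\mathcal F_n(s)\simeq n^{2/3}$ if $|s-n\Psi_1(\theta)|\le An^{2/3}$ and $n$ is large. The constants depend on $A$ and $\theta$ \cite[Theorem~2.1]{SV}.
\item[(P3)] For $s=n\Psi_1(\theta)$, no limit point of the laws of $n^{-1/3}(\mathcal F_n(s)-\E\mathcal F_n(s))$ is a point mass. This follows from the lower bound in \cite[Section~5]{SV}, and also from the limit law in \cite{IS}. We use it only for \eqref{e_main_prob}.
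\end{itemize}

\begin{proof}[Proof of Proposition~\ref{p_ref}]
Let $\kappa>0$, and put $s=2\gamma t/\alpha^2$ and $n=k/b$. In the time variable $s$, and up to deterministic terms, $\hat h/\alpha$ solves the equations of $\mathcal F$. The height at the site $N/(2b)$ is independent of the initial spins and the noises to its right. By (P1), $\hat\Delta/\alpha$ therefore has the law of $\mathcal F_n(s)-\E\mathcal F_n(s)$. Note that
\[
s-n\Psi_1(\theta)=\Psi_1(\theta)\,(vt-k)/b.
\]
So (P2) gives \eqref{e_ref_var} for $|k-vt|\le At^{2/3}$, with any fixed $A$. Changing $k$ to $k'$ changes $\hat\Delta$ by a variable of $L^2$ norm $|k-k'|^{1/2}$. Compare with the $k'\in b\Z$ closest to $vt$. If $A$ is large, the triangle inequality gives \eqref{e_ref_var} for the remaining $k$.

Let $\kappa=0$. Then \eqref{e_ref} is a time change of the open chain with Gaussian potential and drive $1$. By the proof of Lemma~\ref{l_finite}, we may work on $\Z$ at the cost of a bounded error in $L^2$. Let $\Pi,\Pi'$ be independent Poisson processes of rate $1$. Solving the linear equation shows that $\hat\Delta$ is Gaussian. The initial data contribute $\E|k-\Pi_{vt}|-\frac12\E|\Pi_{vt}-\Pi'_{vt}|$ to its variance. The noise contributes
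\[
\int_0^{vt}\PP(\Pi_r=\Pi'_r)\,dr=\tfrac12\E|\Pi_{vt}-\Pi'_{vt}|.
\]
The sum is $\E|k-\Pi_{vt}|\simeq t^{1/2}+|k-vt|$, which is \eqref{e_ref_var}.

Finally let $|k-vt|\le b+1$. The variables $Y=t^{-\beta}\hat\Delta$ are tight, and no limit law is a point mass. This is clear for $\kappa=0$. For $\kappa>0$ it follows from (P3), because by (P1) a bounded change of $s$ has a bounded effect in $L^2$. By compactness there is a constant $A\ge1$ such that, for an independent copy $Y'$ and all large $t$,
\[
\PP\big(A^{-1}\le|Y-Y'|\le A\big)\ge A^{-1}.
\]
With $\xi_0=1/A$ we get $1-|\E e^{i\xi_0Y}|^2=\E[1-\cos(\xi_0(Y-Y'))]\ge c$. This implies \eqref{e_ref_cos}.
\end{proof}

\subsection{Properties of the quantile maps}\label{s_aux_quantile}

Write $p=e^{-V}$. For both choices of $p$, the variables $x$ and $V'(x)$ are centered and have a finite exponential moment under $p$. In the log-gamma case, $V'(x)$ is a multiple of a centered gamma variable. By Bernstein's inequality, for all signs and all $q\ge2$,
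\begin{equation}\label{e_bern}
\Big\|n^{-1/2}\sum_{i\le n}\pm x_i\Big\|_q+\Big\|n^{-1/2}\sum_{i\le n}\pm V'(x_i)\Big\|_q\lesssim q.
\end{equation}
We also use that $q_n$ is log-concave for all $n\ge n_0$. For the reference density this holds with $n_0=1$, since convolution preserves log-concavity. For potentials of the form \eqref{e_psi} it is the convexity of the coarse-grained Hamiltonian \cite[Lemma~29 and Proposition~31]{GOVW}. It is not affected by our normalization.

\begin{proof}[Proof of Lemma~\ref{l_global}]
Write $\rho=\rho_n$, $U=\Phi(Z_n)$ and $\bar U=\min(U,1-U)$. We first prove \eqref{e_slope} together with
\begin{equation}\label{e_cheeger}
\bar U/\rho\lesssim1+\E[\eta^2\mid\sigma]^{1/2}.
\end{equation}

Suppose that $q_{n/2}$ is log-concave. The conditional density of $y_+$ is proportional to $q_{n/2}(y_+)q_{n/2}(\sqrt2\sigma-y_+)$. Its logarithmic derivative in $\sigma$ is non-decreasing in $y_+$. So the conditional quantiles of $y_+$ are non-decreasing in $\sigma$, and the same holds for $y_-$. Along a level set of $U$, both $\sigma+\eta$ and $\sigma-\eta$ are thus non-decreasing in $\sigma$. This means $|\partial_\sigma U|\le\partial_\eta U$, which is \eqref{e_slope}.

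Moreover $\rho(\cdot|\sigma)$ is log-concave, so $\rho$ is a concave function of $U\in(0,1)$. Hence $\rho\ge\bar U\sup\rho$. Chebyshev's inequality gives $\sup\rho\gtrsim\E[\eta^2\mid\sigma]^{-1/2}$, and \eqref{e_cheeger} follows.

In the remaining cases, $p=e^{-\psi}$ and $n\le2n_0$. By \eqref{e_psi}, both $\delta\psi$ and $\delta\psi'$ are bounded. Integrating over the hyperplanes of fixed sum shows that $\log q_{n/2}$ differs from the logarithm of a Gaussian density by a bounded function with bounded derivative. Therefore $\rho\simeq e^{-a_2\eta^2/2}$ and $|\partial_\sigma\log\rho|\lesssim1$. It follows that $|\partial_\sigma U|\lesssim\bar U\lesssim\rho$. This gives \eqref{e_slope} and \eqref{e_cheeger}.

We turn to the moments. For $\sigma$ and $\eta$ use \eqref{e_bern}. The variables $Z_n$ and $Z_n^*$ are standard Gaussian. Next,
\[
\partial_\eta Z_n=\frac\rho{\Phi'(Z_n)},\qquad\Phi'(Z_n)\simeq(1+|Z_n|)\,\bar U.
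\]
So the bound on $1/\partial_\eta Z_n$ follows from \eqref{e_cheeger} and H\"older's inequality.

For $\partial_\eta Z_n$ we must bound $\rho/\bar U$. Integration by parts in the direction of the Haar vector gives
\[
\partial_\eta\log\rho=-\E\Big[n^{-1/2}\sum_{i\le n}\pm V'(x_i)\,\Big|\,\sigma,\eta\Big].
\]
By \eqref{e_bern}, this has $L^q$ norm $\lesssim q$. Fix $\sigma$ and use $U$, which is uniformly distributed, as the variable. Then $\rho/U$ is at most the average of $|\partial_\eta\log\rho|$ over $(0,U)$, and $\rho/(1-U)$ is at most its average over $(U,1)$. Hardy's inequality yields $\|\rho/\bar U\|_q\lesssim q$.

The bounds on $(\partial_\sigma Z_n^*)^{\pm1}$ are proved in the same way, with $q_n$ in place of $\rho$ and no conditioning.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l_expansion}]
\emph{Expansion of the density.} We claim that for large $n$ we have $\sup(q_n+|q_n'|)\lesssim1$, and that for $|y|\le c\sqrt n$
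\begin{equation}\label{e_llt}
\begin{gathered}
\log q_n(y)=\log\Phi'(y)+\frac{\kappa_p}{6\sqrt n}(y^3-3y)+r_n(y),\\
|r_n(y)|+|r_n'(y)|\lesssim\frac{1+y^4}n.
\end{gathered}
\end{equation}
We use Cram\'er's tilting. Let $\mathcal M(\lambda)=\log\int e^{\lambda x}p\,dx$, and choose $\lambda$ with $\mathcal M'(\lambda)=y/\sqrt n$. Let $\kappa_2=\mathcal M''(\lambda)$ and $\kappa_3=\mathcal M'''(\lambda)$. Let $g$ be the density of $n^{-1/2}\sum_ix_i-y$ when the $x_i$ have the tilted density $p_\lambda=e^{\lambda x-\mathcal M(\lambda)}p$. Then for all $w$
\begin{equation}\label{e_tilt}
q_n(y+w)=e^{n\mathcal M(\lambda)-\lambda\sqrt n(y+w)}g(w).
\end{equation}
For $|\xi|\le c\sqrt n$, the characteristic function of $g$ is
\[
e^{-\kappa_2\xi^2/2}\Big(1-\frac{i\kappa_3\xi^3}{6\sqrt n}\Big)+O\Big(\frac{\xi^4+\xi^6}n\,e^{-\xi^2/4}\Big).
\]
Uniformly in small $\lambda$, we have $p_\lambda\ge c$ on $[-1,1]$ and $\int|p_\lambda'|\le C$. So the characteristic function of $p_\lambda$ has modulus at most $\min(1-c',C/|\xi|)$ for $|\xi|\ge c$. The remaining frequencies thus contribute an exponentially small amount to $g$ and $g'$. Fourier inversion shows that $g$ and $g'$ are bounded, and that
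\[
g(0)=(2\pi\kappa_2)^{-1/2}+O(1/n),\qquad
\frac{g'(0)}{g(0)}=-\frac{\kappa_3}{2\kappa_2^2\sqrt n}+O(1/n).
\]
The case $\lambda=0$ gives the bound on $q_n+|q_n'|$. Taylor's formula gives
\begin{align*}
\lambda\sqrt n&=y-\frac{\kappa_py^2}{2\sqrt n}+O\Big(\frac{|y|^3}n\Big),\\
\lambda\sqrt n\,y-n\mathcal M(\lambda)&=\frac{y^2}2-\frac{\kappa_py^3}{6\sqrt n}+O\Big(\frac{y^4}n\Big),
\end{align*}
as well as $\kappa_2=1+\kappa_py/\sqrt n+O(y^2/n)$ and $\kappa_3=\kappa_p+O(|y|/\sqrt n)$. Insert these into the logarithm of \eqref{e_tilt} and into its $w$-derivative, both at $w=0$. This proves \eqref{e_llt}.

\emph{Expansion of the conditional density.} Let $|\sigma|\le\Lambda$ and $|\eta|\le10\Lambda$. We have $y_++y_-=\sqrt2\sigma$ and $y_+^3+y_-^3=(\sigma^3+3\sigma\eta^2)/\sqrt2$. So \eqref{e_llt} gives
\[
\log\rho_n(\eta|\sigma)=\log\Phi'(\eta)+\frac{\kappa_p\sigma}{2\sqrt n}(\eta^2-1)+O\Big(\frac{\Lambda^4}n\Big),
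\]
and the $\sigma$-derivative of the remainder obeys the same bound. Set
\[
T=\eta\Big(1-\frac{\kappa_p\sigma}{2\sqrt n}\Big),\qquad\tilde\rho=\partial_\eta\Phi(T).
\]
Then $\log\tilde\rho$ has the same expansion, and $|\partial_\sigma\log\tilde\rho|\lesssim1$. Hence
\begin{equation}\label{e_bulk}
|\rho_n-\tilde\rho|+|\partial_\sigma(\rho_n-\tilde\rho)|\lesssim\frac{\Lambda^4}n\,\tilde\rho\qquad\text{for }|\eta|\le10\Lambda.
\end{equation}

For $|\eta|>10\Lambda$ we have $|y_\pm|>6\Lambda$. Chernoff's bound gives $\int_{|y|>6\Lambda}q_{n/2}\le2e^{-9\Lambda^2}$. By \eqref{e_llt}, $q_n(\sigma)\ge e^{-\Lambda^2}$ and $|q_n'(\sigma)|\lesssim\Lambda q_n(\sigma)$. In the numerator of $\rho_n$ or $\partial_\sigma\rho_n$, we bound one factor by $\sup(q_{n/2}+|q_{n/2}'|)$ and integrate the other. This gives
\begin{equation}\label{e_tail}
\int_{|\eta|>10\Lambda}\big(\rho_n+|\partial_\sigma\rho_n|\big)\,d\eta\le e^{-2\Lambda^2}.
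\end{equation}
The Gaussian density $\tilde\rho$ satisfies the same bound.

\emph{Expansion of the quantile map.} Now let $|\eta|\le\Lambda$. Then $\Phi'(T)\ge e^{-\Lambda^2}$, and so $e^{-2\Lambda^2}\le\Phi'(T)/n$. Integrate $\rho_n-\tilde\rho$ and its $\sigma$-derivative over $(-\infty,\eta)$ if $T\le0$, and over $(\eta,\infty)$ otherwise. Using \eqref{e_bulk}, \eqref{e_tail} and $\Phi(-|T|)\lesssim\Phi'(T)$, we obtain
\[
|\Phi(Z_n)-\Phi(T)|+\big|\nabla\big(\Phi(Z_n)-\Phi(T)\big)\big|\lesssim\frac{\Lambda^4}n\,\Phi'(T).
\]
Within distance $1/\Lambda$ of $T$, the function $\Phi'$ varies by a bounded factor. Therefore $|Z_n-T|\lesssim\Lambda^4/n$, and $\Phi'(Z_n)/\Phi'(T)=1+O(\Lambda^5/n)$. Since $|\nabla T|\lesssim1$, dividing by $\Phi'(Z_n)$ gives $|\nabla Z_n-\nabla T|\lesssim\Lambda^5/n$.

For $Z_n^*$, take $T^*=\sigma-\kappa_p(\sigma^2-1)/(6\sqrt n)$. By \eqref{e_llt},
\[
q_n=\big(1+O(\Lambda^4/n)\big)\,\partial_\sigma\Phi(T^*)\qquad\text{for }|\sigma|\le10\Lambda.
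\]
The mass of $q_n$ outside this interval is at most $e^{-2\Lambda^2}$, and so is $\Phi(-|T^*|)$ at its endpoints. The previous paragraph now applies with $\sigma$ as the only variable.
\end{proof}

\begin{thebibliography}{DMOW18}

\bibitem[BKS12]{BKS12} M.~Bal\'azs, J.~Komj\'athy and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 48, 2012.

\bibitem[BQS11]{BQS} M.~Bal\'azs, J.~Quastel and T.~Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem[BS10]{BS} M.~Bal\'azs and T.~Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171, 2010.

\bibitem[vBKS85]{BKS85} H.~van Beijeren, R.~Kutner and H.~Spohn. Excess noise for driven diffusive systems. \emph{Phys. Rev. Lett.} 54, 1985.

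\bibitem[CY92]{CY} C.-C.~Chang and H.-T.~Yau. Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium. \emph{Comm. Math. Phys.} 145, 1992.

\bibitem[DGP17]{DGP} J.~Diehl, M.~Gubinelli and N.~Perkowski. The Kardar--Parisi--Zhang equation as scaling limit of weakly asymmetric interacting Brownian motions. \emph{Comm. Math. Phys.} 354, 2017.

\bibitem[DMOW18]{DMOW} D.~Dizdar, G.~Menz, F.~Otto and T.~Wu. The quantitative hydrodynamic limit of the Kawasaki dynamics. arXiv:1807.09850, 2018.

\bibitem[FS06]{FS} P.~L.~Ferrari and H.~Spohn. Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process. \emph{Comm. Math. Phys.} 265, 2006.

\bibitem[GOVW09]{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~G.~Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 45, 2009.

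\bibitem[GPV88]{GPV} M.~Z.~Guo, G.~C.~Papanicolaou and S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118, 1988.

\bibitem[IS17]{IS} T.~Imamura and T.~Sasamoto. Free energy distribution of the stationary O'Connell--Yor directed random polymer model. \emph{J. Phys. A} 50, 2017.

\bibitem[KPZ86]{KPZ} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.

\bibitem[KMT75]{KMT} J.~Koml\'os, P.~Major and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF.~I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 1975.

\bibitem[LQSY04]{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer and H.-T.~Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244, 2004.

\bibitem[LNS23]{LNS} B.~Landon, C.~Noack and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. \emph{Ann. Probab.} 51, 2023.

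\bibitem[MO13]{MO} G.~Menz and F.~Otto. Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential. \emph{Ann. Probab.} 41, 2013.

\bibitem[OY01]{OY} N.~O'Connell and M.~Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96, 2001.

\bibitem[QS23]{QS} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.

\bibitem[QV07]{QV07} J.~Quastel and B.~Valk\'o. $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$. \emph{Comm. Math. Phys.} 273, 2007.

\bibitem[QV13]{QV13} J.~Quastel and B.~Valk\'o. Diffusivity of lattice gases. \emph{Arch. Ration. Mech. Anal.} 210, 2013.

\bibitem[SV10]{SV} T.~Sepp\"al\"ainen and B.~Valk\'o. Bounds for scaling exponents for a $1+1$ dimensional directed polymer in a Brownian environment. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 7, 2010.

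\bibitem[Set03]{Se} S.~Sethuraman. An equivalence of $H_{-1}$ norms for the simple exclusion process. \emph{Ann. Probab.} 31, 2003.

\bibitem[Zai98]{Za} A.~Yu.~Zaitsev. Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments. \emph{ESAIM Probab. Stat.} 2, 1998.

\end{thebibliography}

\end{document}
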